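\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}
\title[Nonexistence below the second critical exponent]{Noncontractible domains in which a supercritical elliptic problem has no positive solution below the second critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem
\[
-\Delta u=u^{p},\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\]
in a bounded smooth domain $\Omega\subset\R^{4}$. For the critical power $p=3$ it has a solution whenever $\Omega$ has nontrivial $\mathbb{Z}/2$-homology, and Rabinowitz asked whether topology also forces existence for larger $p$. Passaseo gave counterexamples for $p\geq5$. We prove that for every $p>3$ close enough to $3$ there is a domain diffeomorphic to $\Sp^{1}\times B^{3}$ in which the problem has no solution. Hence the theorem of Bahri and Coron does not extend to any supercritical interval of powers in dimension four, and the second critical exponent is not the threshold for Rabinowitz's question.

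The domain consists of two chambers joined by thin necks. An a priori estimate reduces the problem to the existence of singular solutions in one chamber, and we show that a generic chamber has none.
\end{abstract}

\section{Introduction}

This paper deals with the problem
\begin{equation}
-\Delta u=u^{p},\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,\label{prob}
\end{equation}
in a bounded smooth domain $\Omega$ of $\R^{N}$, $N\geq3$, when $p$ exceeds the critical power $p_{N}:=\frac{N+2}{N-2}$.

Solvability depends on the shape of $\Omega$. A strictly starshaped domain carries no solution for $p\geq p_{N}$ \cite{po}, while an annulus carries one for every $p>1$ \cite{kw}. For $p=p_{N}$, Bahri and Coron \cite{bc} proved that there is a solution as soon as the reduced $\mathbb{Z}/2$-homology of $\Omega$ does not vanish. Rabinowitz asked whether nontrivial topology is still enough when $p>p_{N}$, see \cite{br}. Passaseo \cite{pa1,pa2} showed that it is not if $p$ is large: for $1\leq k\leq N-3$ he found domains homotopy equivalent to $\Sp^{k}$ with no nontrivial solution for $p\geq p_{N-k}$. Other noncontractible examples were given by Clapp, Faya and Pistoia \cite{cfp} and by Molle and Passaseo \cite{mp}. All these examples rest on identities of Pohozaev type, and they require $p$ to be at least the second critical power $p_{N-1}=\frac{N+1}{N-3}$.

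In the range $p_{N}<p<p_{N-1}$ the known results for noncontractible domains point to existence. Passaseo's own domains have solutions there. Solutions were found in domains with small holes by del Pino, Felmer and Musso \cite{dfm} and by del Pino and Wei \cite{dw}, and near boundary geodesics by del Pino, Musso and Pacard \cite{dmp}. Symmetries and Hopf maps give many more, for instance in the domains with thin spherical holes of \cite{cfp2}; see the survey \cite{cp}. One could therefore expect that, for $N\geq4$, topology forces existence up to the second critical power.

We show that this is false. In dimension four the first two critical powers are $3$ and $5$, and our result is the following.

\begin{theorem}
\label{main}There exists $p_{\ast}>3$ such that, for every $p\in(3,p_{\ast})$ and every integer $g\geq1$, there is a bounded smooth domain $\Omega\subset\R^{4}$, diffeomorphic to the boundary connected sum of $g$ copies of $\Sp^{1}\times B^{3}$, in which problem \eqref{prob} has no solution.
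\end{theorem}

Each of these domains has a solution for $p=3$ by \cite{bc}. So in dimension four the theorem of Bahri and Coron is optimal with respect to the exponent. As far as we know, these are the first counterexamples to Rabinowitz's question below the second critical power in a dimension $N\geq4$.

We obtain $\Omega$ by joining two copies of a starshaped chamber through $g+1$ thin necks. As the necks close, solutions converge to a solution in the chamber. Pohozaev's identity shows that the limit can be neither zero nor smooth, so it has singular points. Each singular point lowers the Fredholm index of the problem by one, so a generic chamber has no such solution.

Theorem \ref{main} makes no assumption on the energy or the Morse index of the solutions. We must therefore also exclude long chains of bubbles, which could be thinner than the necks. This is done by the following estimate.

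\begin{theorem}
\label{bound}There exists $p_{\ast}>3$ such that, for every $p\in(3,p_{\ast})$, all positive solutions of $-\Delta u=u^{p}$ in the ball $B_{2}\subset\R^{4}$ satisfy
\[
\int_{B_{1}}\left(|\nabla u|^{2}+u^{p+1}\right)\leq C(p).
\]
\end{theorem}

Its proof compares two constants. Write $p=3+\epsilon$. The integral of $u^{p}$ per unit length along a long curve cannot exceed $9\sqrt{\epsilon}$, because otherwise it would grow without bound from one scale to the next. On the other hand, a chain of bubbles can only be in equilibrium if this quantity is larger than $9.5\sqrt{\epsilon}$.

Several tools come from earlier work. The monotonicity formula is due to Pacard \cite{pac}, and the absence of concentration in non-integer dimension was exploited by Wang and Wei \cite{ww}. The monotonicity of Gaussian integrals under contractions appears in connection with the Kneser--Poulsen conjecture \cite{al}. The profiles of the singularities were classified in \cite{bv,bpv}, and the transversality argument follows the method of Saut and Temam \cite{st}.

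In Section 2 we bound the mass near a curve, and in Section 3 we prove Theorem \ref{bound}. In Section 4 we define the domains and describe the limits of solutions. In Section 5 we choose the chamber and prove Theorem \ref{main}. The last section contains some remarks on the role of the dimension.

\section{The mass carried by a curve}

From now on $N=4$ and
\[
p=3+\epsilon,\qquad a:=\frac{2}{p-1},\qquad\sigma:=1-a=\frac{\epsilon}{2+\epsilon},\qquad\Lambda:=\log\frac{1}{\epsilon}.
\]
A \emph{solution} in an open set is a positive $C^{2}$-function with $-\Delta u=u^{p}$. In this section and the next, $\epsilon>0$ is small, the constants $c,C>0$ depend neither on $\epsilon$ nor on $u$, and $o(1)$ refers to $\epsilon\to0$, uniformly in $u$. We set
\[
\mu(D):=\int_{D}u^{p},\qquad E(D):=\int_{D}u^{p+1},\qquad e(u):=|\nabla u|^{2}+u^{p+1},
\]
and call $\mu$ the \emph{mass} and $E$ the \emph{energy}. The rescaling $u_{x,r}(y):=r^{a}u(x+ry)$ preserves the equation. It divides masses by $r^{1+\sigma}$ and energies by $r^{2\sigma}$. The fundamental solution is $G(x)=(4\pi^{2}|x|^{2})^{-1}$.

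If $u$ is a solution in $B_{2r}$, the usual test functions give
\begin{equation}
\mu(B_{r})\leq Cr^{1+\sigma},\quad\int_{B_{r}}u^{2}\leq Cr^{2+2\sigma},\quad\int_{B_{r/2}}|\nabla u|^{2}\leq CE(B_{r})+Cr^{2\sigma}.\label{mass}
\end{equation}

Let $D$ be a smooth domain with outer normal $\nu$, and let $u$ be a solution in $D\cap B_{2r}$ which vanishes on $\partial D\cap B_{2r}$, extended by zero. For every Lipschitz field $X$ with compact support in $B_{2r}$,
\begin{equation}
\int\Big[DX(\nabla u,\nabla u)-\Big(\frac{|\nabla u|^{2}}{2}-\frac{u^{p+1}}{p+1}\Big)\operatorname{div}X\Big]=\frac{1}{2}\int_{\partial D}|\nabla u|^{2}X\cdot\nu.\label{poh}
\end{equation}
Assume further that $0\in D$ and that $x\cdot\nu\geq0$ on $\partial D\cap B_{2r}$, which may be empty. Taking $X=\chi x$ with $\chi\geq0$, and testing the equation with $\chi u$, we get
\begin{equation}
\epsilon\int\chi u^{p+1}\leq C\int|\nabla\chi|\left(r\,e(u)+r^{-1}u^{2}\right).\label{cut}
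\end{equation}
Under the same assumptions the function
\[
\Phi(s):=s^{-2\sigma}\int_{B_{s}}\Big(\frac{|\nabla u|^{2}}{2}-\frac{u^{p+1}}{p+1}\Big)+\frac{a}{2}s^{-1-2\sigma}\int_{\partial B_{s}}u^{2}
\]
satisfies $\Phi(0^{+})=0$ and the monotonicity formula \cite{pac}
\begin{equation}
\Phi^{\prime}(s)\geq s^{-2\sigma}\int_{\partial B_{s}}\Big(\partial_{s}u+\frac{au}{s}\Big)^{2}.\label{mon}
\end{equation}
The term coming from $\partial D$ has been dropped because it is nonnegative. Use $\int_{B_{s}}|\nabla u|^{2}=E(B_{s})+\int_{\partial B_{s}}u\partial_{s}u$ and average $\Phi$ over $(r,2r)$ against a smooth weight. This gives
\begin{equation}
\Phi(r)\leq r^{-2\sigma}\Big(\frac{p-1}{2(p+1)}E(B_{2r})+Cr^{-2}\int_{B_{2r}}u^{2}\Big).\label{upper}
\end{equation}

The standard bubbles in $\R^{4}$ have energy $32\pi^{2}/3>105.2$. Below this level solutions are regular.

\begin{lemma}
\label{reg}If $u$ is a solution in $B_{1}$ with $E(B_{1})\leq105$, then $\sup_{B_{1/2}}u\leq C\int_{B_{1}}u$.
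\end{lemma}

\begin{proof}
By Harnack's inequality it suffices to bound $u$ in $B_{3/4}$. Suppose that $\epsilon_{j}\to0$ and that the $u_{j}$ are not uniformly bounded there. The usual selection of blow-up points gives $x_{j}\to x_{0}\in B_{1}$ and $r_{j}\to0$ such that $(u_{j})_{x_{j},r_{j}}$ converges in $C^{2}_{loc}$ to a positive entire solution of $-\Delta U=U^{3}$. By \cite{cgs} it is a standard bubble, and for a bubble $\Phi(s)\to8\pi^{2}/3$ as $s\to\infty$. A subsequence of $(u_{j})$ converges in $L^{2}_{loc}$ to some $u\in L^{4}$. So \eqref{mon} and \eqref{upper}, centered at $x_{j}$, yield
\[
\frac{8\pi^{2}}{3}\leq\frac{105}{4}+Cr^{-2}\int_{B_{2r}(x_{0})}u^{2}
\]
for all small $r$. The last term tends to $0$ with $r$, which is a contradiction.
\end{proof}

We fix the radius
\[
R:=e^{200\Lambda/\epsilon},\qquad\text{so that }R^{\sigma}\leq\epsilon^{-100}.
\]
For a curve $\gamma$ we write $\cU_{r}:=\{x:\operatorname{dist}(x,\gamma)<r\}$.

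\begin{proposition}
\label{curve}Let $u$ be a solution in $B_{10R}$ and let $\gamma$ be a curve in $B_{3R}$ of length $L\geq R$. Then
\[
\mu(\cU_{r})\leq9\sqrt{\epsilon}\,Lr^{\sigma}\qquad\text{for }1\leq r\leq e^{1/\sqrt{\epsilon}}.
\]
\end{proposition}

\begin{proof}
Set $\lambda(r):=\mu(\cU_{r})/(Lr^{\sigma})$ and $K:=e^{\Lambda^{2}}$. By \eqref{mass}, $\lambda(r)\leq C$ for $r\leq R/2$. We will show that
\begin{equation}
1\leq r\leq R^{3/4}\ \text{ and }\ \lambda(r)\geq9\sqrt{\epsilon}\quad\Rightarrow\quad\lambda(Kr)\geq K^{\epsilon/100}\lambda(r).\label{growth}
\end{equation}
If the proposition failed, iterating \eqref{growth} would give $\lambda\geq c/\epsilon$ at a radius between $R^{3/4}$ and $KR^{3/4}$, which is impossible.

Fix $r$ as in \eqref{growth} and write $\lambda:=\lambda(r)$, $M:=\mu(\cU_{r})$ and
\[
\mathcal{I}:=\frac{M^{3}\Lambda^{2}}{16\pi^{2}L^{2}}\geq\epsilon^{3/2}Lr^{3\sigma}.
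\]
Let $k_{t}$ be the heat kernel of $\R^{4}$, and define
\[
V:=\int_{t_{\ast}}^{t^{\ast}}k_{t}\ast(u^{p}1_{\cU_{r}})\,dt,\qquad t_{\ast}:=(r/\epsilon)^{2},\quad t^{\ast}:=(\epsilon Kr)^{2}.
\]

First we show that $\int V^{3}\geq(1-o(1))\mathcal{I}$. For $t_{1},t_{2},t_{3}\geq t_{\ast}$ we have
\[
\int\prod_{i=1}^{3}k_{t_{i}}(x-y_{i})\,dx=c_{0}\exp\Big(-\sum_{i<j}c_{ij}|y_{i}-y_{j}|^{2}\Big),
\]
where the coefficients depend only on the $t_{i}$ and $0<c_{ij}\leq1/t_{\ast}$. Parametrize $\gamma$ by arclength and choose, measurably, $s(y)$ with $|y-\gamma(s(y))|<r$ for $y\in\cU_{r}$. Then
\[
|y-y^{\prime}|^{2}\leq(1+\epsilon)^{2}|s(y)-s(y^{\prime})|^{2}+Cr^{2}/\epsilon.
\]
Hence $\int V^{3}\geq e^{-C\epsilon}\int\widetilde{V}^{3}$, where $\widetilde{V}$ is defined like $V$ after moving the mass at $y$ to the point $(1+\epsilon)s(y)e_{1}$.

Now all the mass lies on a straight segment. Extend this segment by $Kr=o(L)$ at both ends, and translate it orthogonally by a distance $\rho\in[\epsilon^{-2}r,\epsilon^{2}Kr]$. The integral of $\widetilde{V}$ over the resulting segment is at least $(1-o(1))M/(4\pi\rho)$, because the time integral of the heat kernel of $\R^{3}$ is $1/(4\pi\rho)$. By H\"{o}lder's inequality,
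\[
\int\widetilde{V}^{3}\geq(1-o(1))\int_{\epsilon^{-2}r}^{\epsilon^{2}Kr}\frac{M^{3}}{L^{2}(4\pi\rho)^{3}}\,4\pi\rho^{2}d\rho=(1-o(1))\mathcal{I}.
\]

Next we localize this estimate. From \eqref{mass} we get $V\leq C(\epsilon/r)^{a}$. Since $|\cU_{r}|\leq CLr^{3}$, and by the decay of the heat kernel,
\[
\int_{\cU_{r}}V^{3}\leq C\epsilon^{3a}Lr^{3\sigma}=o(\mathcal{I}),\qquad\int_{\R^{4}\smallsetminus\cU_{Kr}}V^{3}\leq CMK^{2}r^{2\sigma}e^{-c/\epsilon^{2}}=o(\mathcal{I}).
\]
The Green function of $B_{9R}$ gives $u\geq V-CR^{-a}$ in $B_{4R}$, and $R^{-3a}|\cU_{Kr}|=o(\mathcal{I})$. Therefore $\int_{\cU_{Kr}\smallsetminus\cU_{r}}u^{3}\geq(1-o(1))\mathcal{I}$. Using H\"{o}lder's inequality and $a\epsilon=2\sigma$ we obtain
\[
\mu(\cU_{Kr}\smallsetminus\cU_{r})\geq(1-o(1))\,\mathcal{I}\Big(\frac{\mathcal{I}}{|\cU_{Kr}|}\Big)^{\epsilon/3}\geq(1-o(1))\frac{\mathcal{I}}{r^{2\sigma}}=(1-o(1))\frac{\lambda^{2}\Lambda^{2}}{16\pi^{2}}M.
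\]
As $81/(16\pi^{2})>0.512$ and $\sigma<\epsilon/2$, it follows that
\[
\lambda(Kr)\geq e^{-\epsilon\Lambda^{2}/2}(1+0.512\,\epsilon\Lambda^{2})\lambda\geq K^{\epsilon/100}\lambda.\qedhere
\]
\end{proof}

\section{The energy bound}

The next lemma bounds the force which the two sides of a well-chosen hyperplane exert on each other. Let $u$ be a solution in $B_{4}$, let $Q^{\prime}\subset Q^{\prime\prime}\subset B_{2}$ be open boxes with $\operatorname{dist}(Q^{\prime},\partial Q^{\prime\prime})\geq\epsilon$, and set $f:=u^{p}1_{Q^{\prime}}$. For a Lipschitz function $\chi$ we define
\[
T(\chi):=\frac{1}{2}\iint f(x)f(y)\,|\chi(x)-\chi(y)|\,|\nabla G(x-y)|\,dx\,dy+\int fu\,|\nabla\chi|.
\]
By a \emph{step} in the variable $x_{i}$ we mean a continuous function of $x_{i}$ which is affine on an interval, equal to $0$ on one side of it and equal to $1$ on the other.

\begin{lemma}
\label{slice}Let $I$ be an interval with $\epsilon\leq|I|\leq2$, and assume that
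\[
\mu(Q^{\prime\prime}\cap\{x_{i}\in I\})\leq\lambda|I|,\qquad E(Q^{\prime\prime})\leq\cE,
\]
where $\epsilon\leq\lambda\leq\epsilon^{1/4}$ and $\epsilon^{-12}\leq\cE\leq e^{1/\sqrt{\epsilon}}$. Then there is a step $\chi$ in $x_{i}$, whose interval is contained in $I$ and has length at most $C/\cE$, such that
\[
T(\chi)\leq\frac{\lambda^{2}\cE}{400\,|I|}.
\]
\end{lemma}

\begin{proof}
Let $m$ be the image of the measure $u^{p}1_{Q^{\prime\prime}}dx$ under $x\mapsto x_{i}$. Set $\theta:=10^{-3}$, $n:=\cE/104$, $\ell:=|I|/n$ and $\kappa:=\ell/3$. Note that $\lambda\ell^{-1/2}\geq c\epsilon^{-5}$.

Remove a piece of length $\theta|I|$ from each end of $I$. Divide the rest into at most $(1+3\theta)n$ intervals $J$ such that
\[
E(Q^{\prime\prime}\cap\{x_{i}\in J\})\leq104,\qquad m(J)\leq\lambda\ell/\theta,\qquad|J|\leq\ell/\theta.
\]
The weights $\omega_{J}:=(|J|-\kappa)^{+}$ satisfy $\sum\omega_{J}\geq(\frac{2}{3}-3\theta)|I|$. Let $t_{J}$ be the midpoint of $J$, let $J^{\circ}$ be the concentric interval of length $(1-\theta)|J|$, and set
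\[
P_{J}:=\int_{\R\smallsetminus J^{\circ}}|t-t_{J}|^{-3/2}dm(t).
\]

We first choose $J$. If $t_{0}$ is an endpoint of one of the intervals, the sum over the intervals lying on one side of $t_{0}$ satisfies
\[
\sum\omega_{J}|t_{0}-t_{J}|^{-3/2}\leq\sup_{l>\kappa}\left[(l-\kappa)(l/2)^{-3/2}+2l^{-1/2}\right]<2.43\,\kappa^{-1/2}.
\]
Here $l$ stands for the length of the first interval with $\omega_{J}>0$, and the later terms are bounded, by convexity, by $\int_{l}^{\infty}s^{-3/2}ds$. Comparing an arbitrary $t$ with the neighboring endpoints we get
\[
\sum_{J:\,t\notin J^{\circ}}\omega_{J}|t-t_{J}|^{-3/2}\leq4.86\,(1-\theta)^{-3/2}\kappa^{-1/2}.
\]
We integrate this over $I$ with respect to $m$. The mass outside $I$ contributes at most $C|I|^{-3/2}=o(\lambda\ell^{-1/2})$ to each $P_{J}$. Hence there is an interval $J$ with
\[
|J|>\kappa\qquad\text{and}\qquad P_{J}\leq12.75\,\lambda\ell^{-1/2}.
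\]
Let $\chi$ be a step with interval $J^{\circ}$.

We have $|\nabla G(x)|=(2\pi^{2}|x|^{3})^{-1}$ and $(s+t)^{3}\geq8(st)^{3/2}$ for $s,t>0$. So the pairs $x,y$ lying on opposite sides of the slab $\Sigma:=Q^{\prime}\cap\{x_{i}\in J^{\circ}\}$ contribute to $T(\chi)$ at most
\[
\frac{1}{16\pi^{2}}\Big(\frac{P_{J}}{2}\Big)^{2}\leq\frac{12.75^{2}}{64\pi^{2}}\,\frac{\lambda^{2}}{\ell}\leq\frac{\lambda^{2}\cE}{404\,|I|}.
\]

It remains to show that the rest of $T(\chi)$ is $o(\lambda^{2}/\ell)$. The function $H:=u-G\ast(u^{p}1_{Q^{\prime\prime}})$ is harmonic in $Q^{\prime\prime}$ and bounded in $L^{1}(B_{2})$, so $|H|\leq C\epsilon^{-4}$ within distance $\epsilon/2$ of $Q^{\prime}$. Since $|\nabla\chi|\leq C/\ell$ and $|x||\nabla G(x)|=2G(x)$, the rest is at most
\[
\frac{C}{\ell}\int_{\Sigma}u^{p}(u+G\ast f)\leq\frac{C}{\ell}\left(E(\Sigma)+\epsilon^{-4}\lambda\ell\right).
\]
So we only need to prove that $E(\Sigma)=o(\lambda^{2})$.

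Let $h:=\theta\kappa/2$ and $x\in\Sigma$. Then $E(B_{h}(x))\leq104$ and $h^{-2\sigma}=1+o(1)$, so Lemma \ref{reg} gives
\[
u(x)\leq Ch^{-4}\int_{B_{h}(x)}u\leq C\int_{Q^{\prime\prime}}\frac{u^{p}(y)\,dy}{h^{2}+|x-y|^{2}}+C\epsilon^{-4}.
\]
By Minkowski's inequality, the $L^{6}$-norm of $u$ on each section $\Sigma\cap\{x_{i}=t_{0}\}$ is at most
\[
C\int(h+|t-t_{0}|)^{-3/2}dm(t)+C\epsilon^{-4}\leq C\left(P_{J}+m(J)h^{-3/2}+\epsilon^{-4}\right)\leq C\lambda\ell^{-1/2}.
\]
Thus $\int_{\Sigma}u^{6}\leq C\lambda^{6}\ell^{-2}$. Finally, $u^{p+1}\leq\tau u^{p}+\tau^{p-5}u^{6}$ for every $\tau>0$. Taking $\tau:=\lambda^{3/2}/\ell$, for which $\tau^{\epsilon}\leq2$, we get $E(\Sigma)\leq C\lambda^{5/2}$.
\end{proof}

Now we show that a thin straight tube of large energy cannot have small mass. Set
\[
w:=\Lambda^{-7},\qquad Q:=(-1,1)\times(-w,w)^{3},
\]
and let $Q^{out}$ be the set of points of $Q$ whose distance to the $x_{1}$-axis exceeds $w/2$.

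\begin{proposition}
\label{tube}No solution in $B_{4}$ satisfies all the inequalities
\begin{gather*}
\mu(Q)\leq19\sqrt{\epsilon},\qquad\mu(Q^{out})\leq\Lambda^{-14}\sqrt{\epsilon},\\
E(\tfrac{1}{2}Q)\geq\epsilon^{-12},\qquad E(Q)\leq\min\{\epsilon^{-110}E(\tfrac{1}{2}Q),\,e^{1/\sqrt{\epsilon}}\}.
\end{gather*}
\end{proposition}

\begin{proof}
Suppose that $u$ does, and let $\eta:=\Lambda^{-2}$. Since $E(Q)\leq\epsilon^{-110}E(\frac{1}{2}Q)$, there is $t=1-O(1/\Lambda)$ such that $t+3\eta\leq1$ and
\[
\cE:=E((t+3\eta)Q)\leq1.001\,E(tQ).
\]
We apply Lemma \ref{slice} nine times, with $Q^{\prime}:=(t+2\eta)Q$ and $Q^{\prime\prime}:=(t+3\eta)Q$.
\begin{itemize}
\item The interval $(-t+\eta,t-\eta)$ gives an increasing step $\xi$ in $x_{1}$ with $2T(\xi)\leq(\frac{361}{1600}+o(1))\epsilon\cE\leq0.23\,\epsilon\cE$.
\item The intervals $\pm(t,t+\eta)$ give two \emph{end steps} in $x_{1}$ with $T\leq\Lambda^{6}\epsilon\cE$.
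\item The intervals $\pm(tw,(t+\eta)w)$ give six \emph{lateral steps} in $x_{2},x_{3},x_{4}$. Their slabs lie in $Q^{out}$, so $T\leq\Lambda^{-1}\epsilon\cE$.
\end{itemize}
We orient the last eight steps so that their product $\chi$ equals $1$ on $tQ$ and vanishes outside $(t+\eta)Q$. Let $c_{-}<c_{+}$ be points in the intervals of the end steps, and define
\[
Y(x):=x-\big(c_{-}+(c_{+}-c_{-})\xi(x)\big)e_{1},\qquad X:=\chi Y.
\]

The function $H:=u-G\ast f$ is harmonic in $Q^{\prime}$, and $|H|+|\nabla H|\leq1/\epsilon$ on the support of $X$. So the identity $\int u^{p}X\cdot\nabla u=-\frac{1}{p+1}\int u^{p+1}\operatorname{div}X$ becomes
\[
\frac{1}{2}\iint f(x)f(y)(X(x)-X(y))\cdot\nabla G(x-y)=-\frac{1}{p+1}\int u^{p+1}\operatorname{div}X+O(1/\epsilon).
\]
We write
\[
X(x)-X(y)=\tfrac{1}{2}(\chi(x)+\chi(y))(x-y)+Z(x,y),\qquad\operatorname{div}X=4\chi+z.
\]
Since $c_{+}-c_{-}\leq2$, the remainders satisfy
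\begin{align*}
|Z(x,y)|&\leq2|\xi(x)-\xi(y)|+|\chi(x)-\chi(y)|\max\{|Y(x)|,|Y(y)|\},\\
|z|&\leq2|\nabla\xi|+|\nabla\chi||Y|.
\end{align*}
Using $x\cdot\nabla G(x)=-2G(x)$ and $1-\frac{4}{p+1}=\frac{\epsilon}{p+1}$ we obtain
\[
\frac{\epsilon}{p+1}\int\chi u^{p+1}\leq\frac{1}{2}\iint f(x)f(y)|Z(x,y)||\nabla G(x-y)|+\int fu|z|+\frac{C}{\epsilon}.
\]

The pairs with $|x-y|\geq w$ contribute at most $Cw^{-3}$. If $|x-y|<w$ and an end step takes different values at $x$ and $y$, then $|Y|\leq Cw$ at both points. Likewise, $|Y|\leq Cw$ where the gradient of an end step does not vanish. Hence the right-hand side is at most
\[
0.23\,\epsilon\cE+Cw\Lambda^{6}\epsilon\cE+C\Lambda^{-1}\epsilon\cE+C/\epsilon=(0.23+o(1))\epsilon\cE.
\]
The left-hand side is at least $0.249\,\epsilon\cE$. This is a contradiction.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{bound}.\quad}Set $\cE_{0}:=\epsilon^{-4}R^{1+\sigma}\leq\epsilon^{-104}R$. Given a solution $u$ in $B_{2}$, let $d(x):=\frac{3}{2}-|x|$ and
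\[
\Theta(t):=\max_{x\in B_{3/2}}(td(x))^{-2\sigma}E(B_{td(x)}(x)).
\]
This function is continuous and tends to $0$ as $t\to0$. If $\Theta(1/20)\leq R^{-2\sigma}\cE_{0}$, the theorem follows from \eqref{mass} by covering. Otherwise $\Theta(t)=R^{-2\sigma}\cE_{0}$ for some $t<1/20$. Rescaling a ball at which the maximum is attained, we obtain a solution $u$ in $B_{10R}$ with
\[
E(B_{R})=\cE_{0},\qquad E(B_{5R})\leq C\cE_{0}.
\]
We will find a box in which this solution contradicts Proposition \ref{tube}.

\smallskip\emph{Step 1: a curve along which $u>1$.} Let $\rho:=\epsilon^{4}+\min\{1,(2-u)^{+}\}$, let $d_{\rho}$ be the distance to $B_{R}$ for the length element $\rho\,ds$, and let $D:=\min_{\partial B_{2R}}d_{\rho}$. Testing the equation with $\min\{u,2\}$ times a cut-off function and using \eqref{mass}, we get
\[
\int_{B_{2R}\cap\{u<2\}}e(u)\leq CR^{1+\sigma}=C\epsilon^{4}\cE_{0}.
\]
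So \eqref{cut} with $\chi:=(1-d_{\rho}/D)^{+}$ gives $\epsilon\cE_{0}\leq CRD^{-1}\epsilon^{4}\cE_{0}$, that is, $D\leq C\epsilon^{3}R$. Hence there is a curve $\Gamma$ from $\overline{B}_{R}$ to $\partial B_{2R}$ whose length is at most $CR/\epsilon$, and whose part in $\{u\leq1\}$ has length at most $C\epsilon^{3}R$. We denote by $\iota$ the length measure on this part.

\smallskip\emph{Step 2: a nearly straight curve.} Let $L(r)$ be the least length of a curve from $\overline{B}_{R}$ to $\partial B_{2R}$ in the closed $r$-neighborhood of $\Gamma$. It is nonincreasing, and $R\leq L(r)\leq CR/\epsilon$. Set $K:=e^{\Lambda^{17}}$. By the pigeonhole principle there is $r\in[1,e^{\Lambda^{47}}]$ with $L(Kr)\geq(1-w^{4})L(r)$. Let $\gamma:[0,L]\to\overline{B}_{2R}$ realize $L:=L(r)$, parametrized by arclength. We call $s$ \emph{good} if
\[
|\gamma(s^{\prime})-\gamma(s)|\geq\min\{(1-w^{3})|s^{\prime}-s|,\,Kr/2\}\qquad\text{for all }s^{\prime}\in[0,L].
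\]
Every other $s$ is an endpoint of an arc whose chord lies in the $Kr$-neighborhood of $\Gamma$ and is shorter than the arc by a factor $1-w^{3}$. Replacing disjoint arcs of this kind by their chords shortens $\gamma$ by at most $w^{4}L$. By Vitali's covering lemma, the parameters which are not good have measure at most $5wL$.

\smallskip\emph{Step 3: the choice of the box.} By Proposition \ref{curve}, the neighborhoods of $\gamma$ satisfy $\mu(\cU_{Kr})\leq(9+o(1))\sqrt{\epsilon}L$. Again by the pigeonhole principle, there is $b\in[\epsilon^{-20}r,Kr/100]$ with
\[
\mu(\cU_{b}\smallsetminus\cU_{wb/4})\leq\Lambda^{-15}\sqrt{\epsilon}L.
\]
Let $\tau:=2b(1+10w)$, and let $\mathcal{G}$ be the set of $s\in[0,L-\tau]$ such that $s$ and $s+\tau$ are good. Then $|\mathcal{G}|=(1-o(1))L$. For $s\in\mathcal{G}$, the arc $\gamma|_{[s,s+\tau]}$ and the linear parametrization of its chord differ by at most $Cw^{3/2}b$. Let $Q_{s}$ be a congruent copy of $bQ$, centered at the midpoint of the chord, with its axis along the chord.

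Every $x\in Q_{s}$ is within $2wb$ of the arc. If $|x-\gamma(s^{\prime})|\leq2wb$, then $\gamma(s^{\prime})$ is within $\tau-6wb<(1-w^{3})\tau$ of both $\gamma(s)$ and $\gamma(s+\tau)$. Since these parameters are good, $s^{\prime}\in(s,s+\tau)$. It follows that
\[
Q_{s}\subset\cU_{b},\qquad Q_{s}^{out}\cap\cU_{wb/4}=\emptyset,
\]
and that each point belongs to $Q_{s}$ for a set of $s\in\mathcal{G}$ of measure at most $\tau$.

In particular, $\int_{\mathcal{G}}\mu(Q_{s})\,ds\leq(18+o(1))\sqrt{\epsilon}\,bL$. So $\mu(Q_{s})\leq19\sqrt{\epsilon}\,b$ for a set of $s\in\mathcal{G}$ of measure at least $L/20$. In the same way, each of the inequalities
\[
\mu(Q_{s}^{out})\leq\Lambda^{-14}\sqrt{\epsilon}\,b,\qquad E(Q_{s})\leq\epsilon^{-105}b,\qquad\iota(Q_{s})\leq\epsilon b
\]
fails only on a set of measure $o(L)$. We fix $s$ for which all four inequalities hold.

The curve $\Gamma$ comes within $wb/10$ of the center of $Q_{s}$. So it meets each sphere with that center and radius between $wb/10$ and $wb/4$. Outside a set of radii of measure at most $\epsilon b$, it does so at a point where $u>1$. By Lemma \ref{reg}, the unit ball around such a point has energy at least $c$. Hence the concentric box of half the size of $Q_{s}$ has energy at least $cwb\geq\epsilon b$.

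Now we rescale $Q_{s}$ to $Q$. As $b\geq\epsilon^{-20}$ and $\log b\leq\Lambda^{48}$, we have $b^{\sigma}=1+o(1)$, and the rescaled solution satisfies all the inequalities in Proposition \ref{tube}. This contradiction proves the theorem.\hfill$\square$

\section{The limit problem}

We now fix $p\in(3,p_{\ast})$, with $p_{\ast}$ so close to $3$ that $\sigma<1/10$ and Lemma \ref{nondeg} below holds. Constants may depend on $p$.

\begin{lemma}
\label{int}There exists $\eta_{0}>0$ with the following property. If $u$ is a solution in $B_{2}$ and $m:=\int_{B_{2}}u$, then $\int_{B_{1}}e(u)\leq Cm^{2}$. If $m\leq\eta_{0}$, then also $\sup_{B_{1}}u\leq Cm$.
\end{lemma}

\begin{proof}
Let $(u_{j})$ be solutions with $\int_{B_{2}}u_{j}\to0$. By Theorem \ref{bound} we may assume that $u_{j}^{p+1}dx$ converges weakly to a Radon measure $\omega$ on $B_{2}$. If $\omega(\overline{B}_{r}(x))<100\,r^{2\sigma}$ for some ball $\overline{B}_{r}(x)\subset B_{2}$, then $u_{j}\to0$ in $C^{1}$ near $x$, by Lemma \ref{reg}. The remaining points form a set of locally finite $2\sigma$-dimensional Hausdorff measure. As $2\sigma<1$, this set misses some sphere $\partial B_{t}$ with $3/2<t<2$. Applying \eqref{cut} with $\nabla\chi$ supported near that sphere, we get $\int_{B_{3/2}}u_{j}^{p+1}\to0$.

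Thus $E(B_{3/2})$ is small when $m$ is small, and Lemma \ref{reg} gives $\sup_{B_{5/4}}u\leq Cm$. Both estimates follow if $m\leq\eta_{0}$. If $m>\eta_{0}$, the first one follows from Theorem \ref{bound}.
\end{proof}

\begin{lemma}
\label{bdry}Let $\varphi\in C^{3}(\R^{3})$ satisfy $\varphi(0)=0$ and $\Vert\varphi\Vert_{C^{3}}\leq1/10$. Let $S$ be its graph and $d(x):=\operatorname{dist}(x,S)$. If $u$ is a solution in $D:=\{x\in B_{4}:x_{4}>\varphi(x_{1},x_{2},x_{3})\}$ which vanishes on $S$, then $u\leq C$ in $\{x\in D\cap B_{1}:d(x)\leq c\}$.
\end{lemma}

\begin{proof}
For $x\in D\cap B_{3}$ with $d=d(x)$ small, let $m(x)$ be the mean value of $u$ on $B_{d/2}(x)$. Since $u$ is positive and superharmonic, Hopf's lemma gives $|\nabla u|\geq c\,m(x)/d$ on $S\cap B_{2d}(x)$. Together with Lemma \ref{int} this yields
\begin{equation}
\int_{B_{d/4}(x)}e(u)\leq Cd^{2}m(x)^{2}\leq Cd\int_{S\cap B_{2d}(x)}|\nabla u|^{2}.\label{whit}
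\end{equation}
Set $P(r):=\int_{S\cap B_{r}}|\nabla u|^{2}$. Let $2\leq r<r+2s\leq3$ and $0<t<cs$. We apply \eqref{poh} with $X$ equal to $e_{4}$ times a cut-off function. Then we sum \eqref{whit} over a Whitney cover of $\{d<t\}$ and use Theorem \ref{bound} in $\{d\geq t\}$. This gives
\[
P(r)\leq\frac{C}{s}\int_{D\cap B_{r+s}}e(u)\leq\frac{C}{s}\left(tP(r+2s)+t^{-4}\right).
\]
Taking for $t$ a small multiple of $s$ we get $P(r)\leq\frac{1}{2}P(r+2s)+Cs^{-5}$, and the standard iteration shows that $P(2)\leq C$.

By \eqref{whit}, $m(x)\leq Cd^{-1/2}$ for $x\in B_{3/2}$. As $a>1/2$, Lemma \ref{int} applies when $d\leq c$ and gives $u\leq Cd^{-1/2}$. Hence $-\Delta u\leq Cd^{-p/2}$, and $(u-Cd^{2-p/2})^{+}$, extended by zero, is subharmonic in $B_{3/2}\cap\{d<c\}$ for suitable $C$ and $c$. It is bounded in $L^{1}$, so it is locally bounded.
\end{proof}

A function $r^{-a}W(\theta)$, in polar coordinates, solves the equation if and only if
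\begin{equation}
-\Delta_{\Sp^{3}}W+a(2-a)W=W^{p}.\label{sphere}
\end{equation}
Since $p<5$ and $(p-1)a(2-a)<3$, the only positive solution on $\Sp^{3}$ is the constant $c_{p}:=(a(2-a))^{1/(p-1)}$, by \cite[Theorem 6.1]{bv}. For $5/3<p<5$ there is exactly one positive solution on the hemisphere $\Sp^{3}_{+}$ which vanishes on the equator, by \cite[Theorem 1.1]{bpv}. We denote it by $W$. It is a decreasing function of the distance to the pole.

\begin{lemma}
\label{nondeg}If $p$ is close to $3$, the Dirichlet operator $-\Delta_{\Sp^{3}}+a(2-a)-pW^{p-1}$ on $\Sp^{3}_{+}$ has exactly one negative eigenvalue and trivial kernel.
\end{lemma}

\begin{proof}
By uniqueness, $W$ is the least energy solution. So it has Morse index one and depends continuously on $p$, and it suffices to show that the kernel is trivial for $p=3$. We use test functions in the spirit of \cite{kl}.

Let $t\in(0,\pi/2)$ be the distance to the pole. The function $-W^{\prime}$ is a nonnegative solution of the linearized equation in the first angular mode, and it does not vanish at $\pi/2$. So all nonradial modes have positive eigenvalues.

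A radial element of the kernel is a second eigenfunction, and changes sign exactly once. Multiply it by $\sin t$ and call the result $\phi$. Set $v:=W\sin t$ and $h:=\sin^{-2}t$. Then
\[
v^{\prime\prime}+hv^{3}=0,\qquad\mathcal{L}\phi:=\phi^{\prime\prime}+3hv^{2}\phi=0.
\]
With $\xi:=t(\frac{\pi}{2}-t)$ and $k:=3\xi^{\prime}-2\xi\cot t$ we have
\[
\mathcal{L}v=2hv^{3},\qquad\mathcal{L}(\xi v^{\prime}-\tfrac{1}{2}\xi^{\prime}v)=-khv^{3}.
\]
Both test functions vanish at $0$ and $\pi/2$, so $\int hv^{3}\phi=\int khv^{3}\phi=0$. From $t\cot t\leq1$ and $|(t\cot t)^{\prime}|\leq t$ we get $k^{\prime}\leq-6+2+\pi^{2}/8<0$. If $t_{0}$ is the zero of $\phi$, then $(k-k(t_{0}))\phi$ has constant sign, which is a contradiction.
\end{proof}

We will use the linear theory of conical points \cite{ko,mapl,lm}. Let $L_{0}=\Delta+r^{-2}V(\theta)$ act on the cone over $\Sp^{3}$, or over $\Sp^{3}_{+}$ with Dirichlet conditions. A complex number $\tau$ is an \emph{indicial root} if $\tau(\tau+2)$ is an eigenvalue of $-\Delta_{\Sp^{3}}-V$. Suppose that $\tau_{1}<\tau_{2}$ are not real parts of roots and that $\phi=O(r^{\tau_{1}})$ as $r\to0$. Then the following hold.
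\begin{enumerate}
\item[(a)] If $L_{0}\phi=O(r^{\tau_{2}-2})$, then up to $O(r^{\tau_{2}})$ the function $\phi$ is a finite sum of separated solutions, belonging to the roots with real part in $(\tau_{1},\tau_{2})$.
\item[(b)] If there is no such root and $|L_{0}\phi|\leq o(r^{-2})|\phi|$, then $\phi=O(r^{\tau_{2}})$.
\end{enumerate}
For $V=pc_{p}^{p-1}=4-a^{2}$ on $\Sp^{3}$, the roots are
\begin{equation}
-1\pm\sqrt{(k+1)^{2}-4+a^{2}},\qquad k=0,1,2,\dots\label{roots}
\end{equation}
For $k=0$ their real part is $-1$. For $k=1$ they are $-1-a$ and $-\sigma$, each of multiplicity four. The others lie outside $[-3,1]$. For $V=pW^{p-1}$ on $\Sp^{3}_{+}$, Lemma \ref{nondeg} shows that exactly two roots, counted with multiplicity, have real part in $[a-2,-a]$, and that these real parts are not endpoints. We fix $\beta>0$ so small that, in this case, no root has real part within $3\beta$ of $-a$.

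Now we define the domains. We write $x=(x^{\prime},x_{4})$ and identify $\R^{3}$ with $\{x_{4}=0\}$. Fix distinct points $z_{0},\dots,z_{g}$ in the open unit ball of $\R^{3}$. A \emph{chamber} is a bounded smooth domain $A\subset\{x_{4}>0\}$ which is strictly starshaped with respect to an interior point, and whose boundary contains the closed unit ball of $\R^{3}$.

Let $\psi:\R^{3}\to[0,\infty)$ be smooth and positive away from the $z_{i}$, and equal to $s:=|x^{\prime}-z_{i}|$ near $z_{i}$. Let $\zeta$ be a smooth nonincreasing function which equals $1$ near $0$ and vanishes on $[\frac{1}{2},\infty)$. For small $\delta>0$ we let $\Omega_{\delta}$ be the union of the two sets
\[
A_{\delta}^{\pm}:=\{(x^{\prime},\pm(x_{4}+\delta\psi(x^{\prime}))):x\in A\}
\]
and the $g+1$ necks
\[
\{x:s<\delta,\ |x_{4}|<\delta,\ x_{4}^{2}>\delta^{2}(s^{2}-\delta^{2}\zeta(s/\delta))\}.
\]
This is a smooth domain made of two balls and $g+1$ one-handles, so it has the type stated in Theorem \ref{main}. In a ball around $z_{i}$, whose radius does not depend on $\delta$, it is given by $\Psi:=\delta^{2}(s^{2}-\delta^{2}\zeta(s/\delta))-x_{4}^{2}<0$. On $\{\Psi=0\}$ we have $(x-z_{i})\cdot\nabla\Psi=2\delta^{4}\zeta-\delta^{3}s\zeta^{\prime}\geq0$. Hence \eqref{cut}, \eqref{mon} and \eqref{upper} hold in $\Omega_{\delta}$ with center $z_{i}$.

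Let $Y\subset A$ and $Z\subset\{z_{0},\dots,z_{g}\}$ be finite sets, not both empty. A \emph{singular solution} in $A$ is a solution $u$ in $A\smallsetminus Y$ which vanishes continuously on $\partial A\smallsetminus Z$ and satisfies, in polar coordinates,
\begin{equation}
\begin{aligned}
u&=c_{p}r^{-a}+O(r^{1/2})&&\text{at each point of }Y,\\
u&=r^{-a}W(\theta)+O(r^{-a+2\beta})&&\text{at each point of }Z.
\end{aligned}\label{asym}
\end{equation}

\begin{proposition}
\label{limit}Let $\delta_{j}\to0$ and let $u_{j}$ solve \eqref{prob} in $\Omega_{\delta_{j}}$. After passing to a subsequence, $u_{j}$ converges in $L^{1}_{loc}(A)$ either to zero or to a singular solution in $A$.
\end{proposition}

\begin{proof}
We say that $v$ is a \emph{limit} in an open set if it is the $L^{1}_{loc}$-limit of solutions whose domains eventually contain each compact subset. By Theorem \ref{bound}, limits lie in $H^{1}_{loc}\cap L^{p+1}_{loc}$, and the set of limits is compact in $L^{1}_{loc}$. We call $x$ \emph{regular} if $\int_{B_{2}}v_{x,r}<\eta_{0}$ for some small $r$. By Lemma \ref{int}, this holds if and only if $v$ is bounded near $x$. In that case every sequence of limits which tends to $v$ converges in $C^{2}$ near $x$.

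At a nonregular point, $\int_{B_{2r}(x)}v^{p+1}\geq cr^{2\sigma}$ for all small $r$. Since $2\sigma<1$, the nonregular points cannot fill a segment. In particular, a limit which is homogeneous of degree $-a$ is regular away from the origin.

Now let $u$ be the limit of a subsequence of $(u_{j})$ in $A$. By Lemma \ref{bdry}, the convergence is $C^{2}$ near $\partial A$, away from the $z_{i}$.

Let $y\in A$ be nonregular, and let $r:=|x-y|$. Applying \eqref{mon} and \eqref{upper} to $u_{j}$ and passing to the limit, we get
\begin{equation}
\int r^{-2\sigma}\Big(\partial_{r}u+\frac{au}{r}\Big)^{2}dx<\infty\label{hom}
\end{equation}
over a neighborhood of $y$. This integral is invariant under rescaling. So every accumulation point of $u_{y,t}$ as $t\to0$ is a nonzero homogeneous limit, and therefore equals $c_{p}|x|^{-a}$. Thus $y$ is an isolated nonregular point, and $\phi:=u-c_{p}r^{-a}=o(r^{-a})$.

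By (b) and \eqref{roots}, $\phi=O(r^{-2\sigma})$. Then $L_{0}\phi=O(r^{a-4\sigma-2})$ with $a-4\sigma>1/2$, and (a) gives
\[
\phi=r^{-\sigma}\,b\cdot\theta+O(r^{1/2})\qquad\text{for some }b\in\R^{4},
\]
with the corresponding estimate for the gradient. The flux
\[
\int_{\partial B_{t}(y)}\Big[\Big(\frac{|\nabla u|^{2}}{2}-\frac{u^{p+1}}{p+1}\Big)\nu-\partial_{\nu}u\,\nabla u\Big]
\]
vanishes for each $u_{j}$, because $u_{j}$ is smooth in $B_{t}(y)$. Hence it vanishes for $u$. With $u_{0}:=c_{p}r^{-a}$, the part of the flux which is linear in $\phi$ is $-\int_{\partial B_{t}(y)}(u_{0}^{p}\phi\,\theta+u_{0}^{\prime}\nabla\phi)$. It tends to $\pi^{2}a^{2}c_{p}b$ as $t\to0$, and the other terms tend to zero. So $b=0$, which gives the first line of \eqref{asym}.

Next we consider a point $z_{i}$. By Theorem \ref{bound} and Lemma \ref{bdry}, $e(u_{j})$ has bounded integral over a fixed annulus around $z_{i}$. By \eqref{cut}, the energy of $u_{j}$ inside the annulus is bounded too. So \eqref{hom} holds over the intersection of $A$ with a ball centered at $z_{i}$.

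Lemma \ref{bdry} applies to $u_{j}$ at every fixed scale around $z_{i}$, if $j$ is large. Hence $u\leq Cr^{-a}$ in $\{x_{4}<cr\}$, where now $r:=|x-z_{i}|$. As before, every accumulation point of $u_{z_{i},t}$ is homogeneous, and the convergence is $C^{2}$ up to the boundary, away from the origin. It follows that $u$ is regular in a punctured neighborhood of $z_{i}$ and that the only possible accumulation points are $0$ and $r^{-a}W$. By continuity in $t$, only one of them occurs. If it is $r^{-a}W$, then (b) gives the second line of \eqref{asym}. If it is $0$, then (b) with $V=0$ shows that $u$ is bounded near $z_{i}$, so there is no singularity.

Thus $u$ has finitely many singular points, all of the form \eqref{asym}. If there is at least one, then $u$ is a singular solution. If there is none, then $u=0$ by Pohozaev's theorem, because $A$ is strictly starshaped.
\end{proof}

\section{The choice of the chamber}

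\begin{proposition}
\label{generic}There is a chamber which has no singular solution.
\end{proposition}

\begin{proof}
Let $A_{0}$ be a convex chamber whose boundary contains the graph of a smooth function $\varphi_{0}>0$ over the closed unit ball $\overline{B}$ of $\R^{3}$. Choose $h_{k}\in C_{c}^{\infty}(B)$, $k\geq1$, with $\Vert h_{k}\Vert_{C^{k+3}}\leq1$, which span a dense subspace of $L^{2}(B)$. For $t$ in a small ball of $\ell^{1}$, let $A_{t}$ be the chamber obtained by replacing $\varphi_{0}$ with $\varphi_{0}+\sum t_{k}h_{k}$. We will show that the set of $t$ for which $A_{t}$ has a singular solution is meager. The proposition then follows from Baire's theorem.

Fix $Z$, a parameter $t^{0}$ and distinct points $y_{1}^{0},\dots,y_{m}^{0}\in A_{t^{0}}$, with $m+\#Z\geq1$. By separability, it suffices to consider $t$ near $t^{0}$ and sets $Y=\{y_{1},\dots,y_{m}\}$ with $y=(y_{i})$ near $y^{0}$. Choose diffeomorphisms $\Xi_{t,y}:\overline{A}_{t^{0}}\to\overline{A}_{t}$ which depend smoothly on $(t,y)$ in the $C^{3}$-norm, are the identity near the $z_{i}$, and are the translation by $y_{i}-y_{i}^{0}$ near $y_{i}^{0}$.

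Let $r$ be the distance to $\{y_{1}^{0},\dots,y_{m}^{0}\}\cup Z$. Let $\omega$ be a positive weight which equals $r^{-a+\beta}$ near $Z$ and equals $1$ outside a small neighborhood of $Z$. Let $\mathcal{X}$ and $\mathcal{Y}$ be the separable Banach spaces of functions on $A_{t^{0}}$ with norms
\[
\Vert\phi\Vert_{\mathcal{X}}^{5}:=\sum_{k=0}^{2}\int\left(\omega^{-1}r^{k}|\nabla^{k}\phi|\right)^{5}r^{-4},\qquad\Vert f\Vert_{\mathcal{Y}}^{5}:=\int\left(\omega^{-1}r^{2}|f|\right)^{5}r^{-4},
\]
where the elements of $\mathcal{X}$ vanish on the boundary. By Sobolev's inequality, $|\phi|\leq C\omega\Vert\phi\Vert_{\mathcal{X}}$.

Fix a function $u_{0}$ which equals the leading terms in \eqref{asym} near the singular points, is of class $C^{2}$ elsewhere, and vanishes on the boundary. We define
\[
\mathcal{F}(t,y,\phi):=\left(\Delta u+|u|^{p-1}u\right)\circ\Xi_{t,y},\qquad\text{where }u:=(u_{0}+\phi)\circ\Xi_{t,y}^{-1}.
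\]
Near the singular points $u_{0}$ is an exact solution and $|u_{0}|+\omega\leq Cr^{-a}$. Hence $\mathcal{F}$ is a $C^{1}$-map with values in $\mathcal{Y}$. By \eqref{asym} and elliptic estimates, each singular solution under consideration is a zero of $\mathcal{F}$ with $\phi\in\mathcal{X}$. We study $\mathcal{F}$ near such a zero. After a change of variables we may assume that $\Xi_{t,y}$ is the identity there.

First we compute the index of $L:=\partial_{\phi}\mathcal{F}=\Delta+pu^{p-1}$. The exponents of the weight are $0$ at the points of $Y$ and $-a+\beta$ at the points of $Z$. They are not real parts of indicial roots, so $L:\mathcal{X}\to\mathcal{Y}$ is a Fredholm operator \cite{mapl,lm}.

Replace each exponent $\tau$ by the dual exponent $-2-\tau$. Since $L$ is formally self-adjoint, this changes the sign of the index. On the other hand, by the index change formula \cite{mapl,lm}, it increases the index by the number of roots crossed, counted with multiplicity. This number is $2+4+4=10$ at each point of $Y$, by \eqref{roots}, and $2$ at each point of $Z$. Therefore $\operatorname{ind}L=-5m-\#Z$. As $y$ has $4m$ components,
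\begin{equation}
\operatorname{ind}\partial_{(y,\phi)}\mathcal{F}=-m-\#Z<0.\label{index}
\end{equation}

Next we show that the full derivative of $\mathcal{F}$ is surjective. Its range is closed, because it contains the range of $L$. Let $v\in\mathcal{Y}^{\ast}$ annihilate it. Then $Lv=0$ in $A_{t}\smallsetminus Y$ and $v=0$ on $\partial A_{t}\smallsetminus Z$. The field $X_{k}:=\partial_{t_{k}}\Xi_{t,y}$ vanishes near the singular points, and $\partial_{t_{k}}\mathcal{F}=-L(X_{k}\cdot\nabla u)$. So Green's formula gives
\[
0=\int_{\partial A_{t}}\partial_{\nu}u\,\partial_{\nu}v\,X_{k}\cdot\nu=\int_{B}\partial_{\nu}u\,\partial_{\nu}v\,h_{k}\,dx^{\prime}\qquad\text{for all }k,
\]
where the normal derivatives are evaluated on the graph over $B$. By Hopf's lemma $\partial_{\nu}u\neq0$ there. Hence $\partial_{\nu}v=0$ on the graph, and $v=0$ by unique continuation.

Thus, near the singular solutions, $\mathcal{F}^{-1}(0)$ is a separable Banach manifold of class $C^{1}$. By \eqref{index}, the projection $(t,y,\phi)\mapsto t$ is a Fredholm map of negative index on it. By the Sard--Smale theorem \cite{sm}, its image is meager.
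\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.\quad}Let $A$ be the chamber given by Proposition \ref{generic}. We claim that \eqref{prob} has no solution in $\Omega_{\delta}$ if $\delta$ is small enough.

Otherwise there are $\delta_{j}\to0$ and solutions $u_{j}$ in $\Omega_{\delta_{j}}$. We apply Proposition \ref{limit} to $u_{j}$ and to its reflection in $\{x_{4}=0\}$. After passing to a subsequence, $u_{j}$ tends to zero in $A$ and in the mirror image of $A$. By Lemmas \ref{int} and \ref{bdry}, the convergence is uniform outside every neighborhood of $\{z_{0},\dots,z_{g}\}$.

Set
\[
\kappa_{j}^{2}:=\int_{\Omega_{\delta_{j}}}|\nabla u_{j}|^{2}=\int_{\Omega_{\delta_{j}}}u_{j}^{p+1},\qquad v_{j}:=u_{j}/\kappa_{j}.
\]
The functions $v_{j}$ are bounded in $H^{1}$ and satisfy $-\Delta v_{j}=u_{j}^{p-1}v_{j}$. Away from the $z_{i}$, a subsequence converges in $C^{1}$, up to the boundary, to a harmonic function which belongs to $H_{0}^{1}$ of each chamber. This function is zero. So, for every small $\rho>0$,
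\[
\int_{\Omega_{\delta_{j}}\smallsetminus\bigcup_{i}B_{\rho}(z_{i})}\left(e(u_{j})+u_{j}^{2}\right)=o(\kappa_{j}^{2}).
\]
By \eqref{cut}, centered at $z_{i}$, the integral of $u_{j}^{p+1}$ over $B_{\rho}(z_{i})$ is also $o(\kappa_{j}^{2})$. Therefore $\kappa_{j}^{2}=o(\kappa_{j}^{2})$, which is a contradiction.\hfill$\square$

\section{Final remarks}

A formal computation, which is not used in the proofs, explains why the argument works in dimension four. Consider a straight row of bubbles at unit distance from each other, each of mass $M$. Its two halves attract each other with force $M^{2}/12$. Pohozaev's identity requires this force to be $\frac{\epsilon}{4}\cdot\frac{32\pi^{2}}{3}$ to leading order, so $M^{2}\approx32\pi^{2}\epsilon$.

The potential of the row is $M/(4\pi r)$ at distance $r$, and its cube just fails to be integrable over the cross-section $\R^{3}$. As in the proof of Proposition \ref{curve}, this forces $M^{2}\leq(8\pi^{2}+o(1))\epsilon$. Both quantities are of order $\epsilon$, and the constants are incompatible.

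For $N\geq5$ the potential of a row decays like $r^{3-N}$, and its critical power is integrable at infinity over the cross-section. So this obstruction disappears, and our argument says nothing about those dimensions. It also gives no information on sign changing solutions, and no explicit value for $p_{\ast}$. We do not know whether Theorem \ref{main} holds in the whole interval $3<p<5$.

\end{document}
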